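# Global regularity for the one-dimensional cubic fractional Schrödinger equation in the full energy-subcritical range

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that smooth solutions of $iu_t=|D|^\alpha u+|u|^2u$, on the circle or the line, are global for every $\alpha\in(\frac12,1)$, and that their Sobolev norms grow at most polynomially. This was known for $\alpha>\frac23$, and $\alpha=\frac12$ is the energy-critical exponent. For all $\alpha\in(0,1)$ and either sign of the nonlinearity, we show that any Sobolev norm above scaling controls the lifespan. The proof rests on a nonlinear smoothing estimate for $|\hat u|^2$, obtained with frequency cutoffs that move with the solution.

## 1. Introduction

Let $\mathbb X$ be $\mathbb R$ or $\mathbb T=\mathbb R/2\pi\mathbb Z$. We study
$$
i\partial_tu=\omega(D)u+\iota|u|^2u,\qquad u(0)=u_0,\qquad \omega(\xi)=|\xi|^\alpha,\quad \iota=\pm1. \tag{1}
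$$
This is the Majda–McLaughlin–Tabak model [MMT] without derivatives in the nonlinearity. It conserves $\|u\|_2^2$ and the energy $\frac12\||D|^{\alpha/2}u\|_2^2+\frac\iota4\|u\|_4^4$. Its scaling exponent is
$$s_c=\frac{1-\alpha}2,$$
so the energy space $H^{\alpha/2}$ is subcritical exactly when $\alpha>\frac12$. The global regularity problem asks whether, for $\iota=1$, smooth solutions are global throughout this range.

### Previous results

Global regularity is elementary for $\alpha>1$. For $\alpha=1$ see Gérard and Grellier [GG].

For $\alpha<1$, local well-posedness is known in $H^s$ for $s>\frac{2-\alpha}4$ (Hong and Sire [HS], Dinh [D1, D2], Schippa [S]). This covers the energy space only if $\alpha>\frac23$. Thirouin [T] proved global regularity and polynomial growth on $\mathbb T$ for $\frac23<\alpha<1$; see [D1] for global existence on $\mathbb R$. To my knowledge, no large-data global result was known for $\alpha<\frac23$. (Papers that write the operator as $(-\Delta)^\alpha$ denote the threshold $\frac{2-\alpha}4$ by $\frac{1-\alpha}2$. It should not be confused with our $s_c$.)

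There are also small-data results on $\mathbb R$. Ionescu and Pusateri [IP] treat localized data for $\alpha=\frac12$. Ifrim and Tataru [IT3] obtain global solutions under smallness of the critical norm, for smooth convex dispersion relations and a nonlinearity of the matching sign. Our $\omega$ is concave on each half-line, so the sign $\iota=1$ is *focusing* in their sense. For focusing problems with Schrödinger dispersion and data of size $\epsilon$, they prove bilinear estimates up to time $\epsilon^{-6}$ [IT2]. After rescaling, approaching $\alpha=\frac12$ calls for transversal bilinear estimates up to time $\epsilon^{-k}$ for every $k$.

### New results

**Theorem 1.** *Let $\frac12<\alpha<1$, $\iota=1$ and $\sigma>\frac12$. Then (1) is globally well-posed in $H^\sigma(\mathbb X)$, and*
$$\|u(t)\|_{H^\sigma}\le C(1+\|u_0\|_{H^\sigma}+|t|)^C,\qquad C=C(\alpha,\sigma).$$

**Theorem 2.** *Let $0<\alpha<1$, $\iota=\pm1$, $s_c<s\le\sigma$ and $\sigma>\frac12$. There is $C=C(\alpha,s,\sigma)$ such that the maximal solution with data $u_0\in H^\sigma(\mathbb X)$ has the following properties.*

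*(a) If it exists on $[0,T]$, then*
$$\sup_{[0,T]}\|u\|_{H^\sigma}\le C\Big(1+T+\|u_0\|_{H^\sigma}+\sup_{[0,T]}\|u\|_{H^s}\Big)^C.$$

*(b) It exists for $0\le t\le C^{-1}(1+\|u_0\|_{H^s})^{-C}$, and satisfies $\|u(t)\|_{H^s}\le C(1+\|u_0\|_{H^s})$ there.*

On $\mathbb T$, part (b) fails for $0<s<s_c$ by the norm inflation theorem of Oh and Wang [OW, Theorem 1.2]. So its range is sharp up to the endpoint. We make no global claim for the critical case $\alpha=\frac12$, and no uniqueness claim for data that lie only in the energy space.

Both theorems follow from a smoothing estimate. Let $d\mu_t=|\hat u(t,\xi)|^2d\xi$, normalized to have mass $\|u\|_2^2$. On $\mathbb T$, frequency integrals are sums. For $p<q$ define the ramp
$$H_{p,q}(\xi)=\frac{(\xi-p)_+-(\xi-q)_+}{q-p}.$$

**Theorem 3.** *Let $0<\alpha<1$, $s>s_c$, $T\le1$ and $E\ge1$. Let $u\in\bigcap_kC([0,T];H^k)$ solve (1), and suppose that*
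$$
\mu_t(\{|\xi|\ge r\})\le E(1+r)^{-2s}\qquad(r\ge0,\ 0\le t\le T). \tag{2}
$$
*Then for every dyadic $N\ge1$,*
$$\Big|\int H_{N,2N}(|\xi|)\,d(\mu_T-\mu_0)\Big|\le CE^CN^{-2s-\delta}.$$
*The constants $C,\delta>0$ depend only on $\alpha$ and $s$, and are uniform for $s$ in compact subsets of $(s_c,\infty)$.*

### Method

Our argument has a parallel in the work of Demirbas, Erdoğan and Tzirakis [DET]. For $1<\alpha<2$ they use the curvature of $\omega$ to prove
$$|\omega(n+k)-\omega(n+j+k)+\omega(n+j)-\omega(n)|\gtrsim|jk|\,(|n|+|j|+|k|)^{\alpha-2}.$$
They deduce that the nonlinear effect is smoother than the solution, and combine this gain with conservation of energy.

For $\alpha<1$ their inequality fails, because there are nontrivial resonances. However, its limit after dividing by $j$ and letting $j\to0$ survives as a separation of group velocities. We use this separation in an interaction Morawetz identity [CKSTT, PV], in the frequency-localized, translation-uniform form of Ifrim and Tataru [IT1]. We then prove smoothing for $|\hat u|^2$ instead of for the Duhamel term.

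The new ingredient is the choice of cutoffs. A fixed frequency cutoff may pass through the spectrum of a soliton, whose self-interaction is not perturbative. Our cutoffs are constant on the intervals where $\mu_t$ is concentrated. Their motion is governed by the quantities $\frac d{dt}\int H_{p,q}\,d\mu_t$, where $p$ and $q$ are points of low density. By conservation of mass and momentum, only interactions that straddle $p$ or $q$ contribute. This yields a bilinear estimate that improves itself.

## 2. Preliminaries

In Sections 2–5, $u$ is as in Theorem 3. Put
$$\kappa=\min(1,2s)-(1-\alpha)=\alpha-(1-2s)_+.$$
Then $0<\kappa\le\alpha$ and $\kappa<2s$.

We write $X\lessapprox Y$ for $X\le C(E\log(2+N))^CY$, where $N$ is the largest frequency parameter in the estimate. The constants here and in $\lesssim$ are independent of $u,T,E$, and locally uniform in $s$. They may depend on a dyadic constant $R=R(\alpha)\ge2^{20}$, which is fixed in Lemma 4.3.

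The letters $K,L$ denote dyadic numbers $\ge1$. Fix a smooth $\chi:\mathbb R\to[0,1]$, supported in $[-2,2]$ and equal to $1$ on $[-1,1]$. Fix a smooth $\psi\ge0$, supported in $[-1,1]$, with $\sum_{j\in\mathbb Z}\psi(\cdot-j)=1$. Set
$$v_{z,K}=\psi((D-z)/K)v.$$
If $|\hat v|\le|\hat u|1_{[-L,L]}$, then (2) and Cauchy–Schwarz on dyadic shells give
$$
\|v\|_\infty^2\lesssim\|\hat v\|_1^2\lessapprox L^{(1-2s)_+}. \tag{3}
$$

**Lemma 2.1.** *For $z,z'\neq0$,*
$$|\omega'(z)-\omega'(z')|\ge c_\alpha|z|^{\alpha-1}\min(1,|z-z'|/|z|).$$

*Proof.* By symmetry and scaling take $z=1$. For $z'<0$ the left side is at least $\alpha$. For $z'>0$ use that $\omega'$ is strictly decreasing on $(0,\infty)$ and $\omega''(1)\ne0$. ∎

### Kernels

We regard functions on $\mathbb T$ as periodic functions on $\mathbb R$, so multipliers always act by convolution on $\mathbb R$. Let
$$\nu_N(y)=\min(N,|y|^{-1},|y|^{-2}).$$
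Then $\|\nu_N\|_1\lessapprox1$. Also $\nu_N*\nu_N(y)\le2\|\nu_N\|_1\nu_N(y/2)\lessapprox\nu_N(y)$.

Call a multiplier *tame* if its kernel is $O(\nu_N)$. A smooth bump adapted to an interval of length between $1$ and $O(N)$ is tame.

Call $a$ *polygonal* if it is continuous and affine between consecutive integers. If it has compact support, its kernel is
$$\frac1{2\pi}\Big(\frac{\sin(y/2)}{y/2}\Big)^2\sum_na(n)e^{iny}.$$
By summation by parts, a polygonal multiplier supported in $|\xi|\lesssim N$ with total variation $V$ has kernel $O(V\nu_N)$.

For a set of times $\mathcal J$ define
$$B_N(f,g)=\int_{\mathbb R}\nu_N(y)\|f(\cdot+y)g\|_2^2\,dy,\qquad [f,g]_{\mathcal J}=\sup_y\int_{\mathcal J}\|f(t,\cdot+y)g(t)\|_2^2\,dt.$$
Then $\int_{\mathcal J}B_N(f,g)\,dt\lessapprox[f,g]_{\mathcal J}$. The square root of $[f,g]_{\mathcal J}$ is a translation-invariant seminorm in each argument. Applying a tame multiplier to $f$ or $g$, even a time-dependent one, therefore costs only a logarithmic factor.

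**Lemma 2.2.** *Modify the form $\int Wv_1\bar v_2v_3\bar v_4\,dx$ by inserting a symbol in $(\xi_1,\dots,\xi_4)$ with kernel $O(\prod_i\nu_N(y_i))$, and boundedly many tame multipliers acting on the $v_i$ or on their products. For any splitting $\{i,j\}\cup\{k,l\}=\{1,2,3,4\}$, the result is*
$$\lessapprox\|W\|_\infty B_N(v_i,v_j)^{1/2}B_N(v_k,v_l)^{1/2}.$$
*It is also $\lessapprox\|W\|_\infty\prod_i\|v_i\|_4$.*

*Proof.* Write the form as a superposition of products of translates, and bound each kernel by $\nu_N$. The relative translation of any two factors is then distributed according to a convolution power of $\nu_N$, times a power of $\|\nu_N\|_1$. This is $\lessapprox\nu_N$. Cauchy–Schwarz in $x$ and the translation parameters gives the first bound. Hölder's inequality gives the second. ∎

### Pairs and light points

A *pair* is a triple $P=(z,z',K)$ with
$$z,z'\in K\mathbb Z,\qquad|z|\ge|z'|,\qquad RK\le|z-z'|\le100RK.$$
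Write $z_P=z$, $K_P=K$, $N_P=|z|\ge RK/2$, and $b_P(t)=B_{N_P}(u_{z,K},u_{z',K})$. The pair is *coarse* if $N_P\le1000RK$, and *fine* otherwise. It is *near* $n$ if $|z-n|\le100RK$. In that case $N_P\sim|n|+K$.

For $\Lambda\ge1$, say that $(\xi,K)$ is *$\Lambda$-light at time $t$* if
$$\mu_t([\xi-\ell,\xi+\ell])\le\Lambda E|\xi|^{-1-2s}\ell\qquad\text{for all }K\le\ell\le|\xi|/2.$$
For $\ell\gtrsim|\xi|$ this inequality follows from (2), with $\Lambda=O(1)$. Using inclusion of intervals for smaller $\ell$, we obtain two rules.

**(L1)** If $K\gtrsim|\xi|$, then $(\xi,K)$ is $O(1)$-light at all times.

**(L2)** If $(\xi,K)$ is $\Lambda$-light and $K+|\xi-\xi'|\lesssim K'$, then $(\xi',K')$ is $O(\Lambda)$-light.

## 3. Flux through a frequency

Let $\Theta_L=\prod_{1\le i<j\le4}\chi((\xi_i-\xi_j)/(16RL))$ for $L\ge1$, and put $\Theta_{1/2}=0$. A *box* consists of a scale $L$ and centres $z_1,\dots,z_4\in L\mathbb Z$. Its symbol is
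$$(\Theta_L-\Theta_{L/2})\prod_i\psi((\xi_i-z_i)/L).$$
These symbols sum to $1$. Each equals $\prod_i\psi((\xi_i-z_i)/L)$ times a smooth bump with kernel $O(\prod_i\nu_L(y_i))$, so Lemma 2.2 applies to it.

On the support of a box, $\rho=\max|\xi_i-\xi_j|$ is at most $32RL$. If $L\ge2$, it is at least $8RL$. A box is *near* $n$ if $|z_i-n|\le100RL$ for all $i$. There are $O(1)$ such boxes at each scale.

Put $\zeta=\xi_1-\xi_2+\xi_3-\xi_4$.

**Pairing property.** *If $L\ge2$ and the support contains a point with $|\zeta|\le RL$, then the four centres split into two pairs of scale $L$.*

Indeed, let $j=\xi_1-\xi_2$ and $k=\xi_3-\xi_2$. Then $\xi_4-\xi_3=j-\zeta$, $\xi_4-\xi_1=k-\zeta$, and $8RL\le|j|+|k|+|\zeta|$. So for one of the splittings $12|34$ and $23|14$, both differences have size between $2RL$ and $32RL$.

For an integer $n\ne0$ and $Q\ge1$, define
$$\beta_Q(n)=|n|^{-2s}+\sum_{P\text{ near }n}\min(1,K_P/Q)\,(1+K_P/|n|)^s\,b_P.$$

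Let $\mathcal Q_H(v^1,v^2,v^3,v^4)$ be the form $\int v^1\overline{v^2}v^3\overline{v^4}\,dx$ with the symbol $H(\xi_1)-H(\xi_2)+H(\xi_3)-H(\xi_4)$ inserted. For real $H$, equation (1) gives
$$
\frac d{dt}\int H\,d\mu_t=\frac{i\iota}2\mathcal Q_H(u,u,u,u). \tag{4}
$$

**Lemma 3.1.** *Let $p<q$ be integers with $|p|\sim|q|\sim r\ge1$, and let $H=H_{p,q}$. Only boxes near $p$ or $q$ contribute to $\mathcal Q_H(v^1,\dots,v^4)$. A box with $L\ge2$ contributes*
$$
\lessapprox\min\Big(1,\frac L{q-p}\Big)B_{r+L}(v^i_{z_i,L},v^j_{z_j,L})^{1/2}B_{r+L}(v^k_{z_k,L},v^l_{z_l,L})^{1/2}, \tag{5}
$$
*where $ij|kl$ is given by the pairing property. A box with $L=1$ contributes $\lessapprox(q-p)^{-1}\prod_i\|v^i_{z_i,1}\|_2$. Consequently,*
$$
\Big|\frac d{dt}\int H_{p,q}\,d\mu_t\Big|\lessapprox\beta_{q-p}(p)+\beta_{q-p}(q). \tag{6}
$$

*Proof.* Since $\zeta=0$, the symbol vanishes when $H$ is affine on the convex hull of the $\xi_i$. Otherwise the hull contains $p$ or $q$, and the box is near that point.

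Subtracting a constant from $H$ does not change the symbol. On a given box we may therefore replace $H$ by a polygonal function supported in $|\xi|\lesssim r+L$, with variation $O(\min(1,L/(q-p)))$. Now apply Lemma 2.2, together with Bernstein's inequality when $L=1$.

Summing over boxes gives (6). The factor $(1+K_P/|n|)^s$ in $\beta_Q$ absorbs the logarithms at scales larger than $r$. ∎

We also need a version with a spatial weight. Suppose $g$ has Fourier support in an interval of length $8K'$, and let
$$
W=(1\pm\partial_x)^{-1}|g|^2. \tag{7}
$$
Then $\|W\|_\infty\lesssim\|g\|_2^2$ and $|\hat W(\zeta)|\lesssim\|g\|_2^2/(1+|\zeta|)$. Moreover, $\hat W$ is supported in $[-8K',8K']$. For $N\gtrsim|n|+K'$ put
$$\mathcal S(n,g)=\sum_{L<16K'/R}\ \sum_{\substack{w,w'\in L\mathbb Z\\|w-n|,|w'-n|\le100RL}}L^{-1}\|u_{w,L}\|_\infty^2\,B_N(u_{w',L},g).$$

**Lemma 3.2.** *Let $n\ne0$ be an integer. Let $a$ be real and polygonal, supported in $|\xi|\lesssim|n|$, with variation $O(1)$. Then*
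$$\Big|\int W\,\overline{a(D)u}\;\big[H_{n-1,n}(D),|u|^2\big]u\,dx\Big|\lessapprox\|g\|_2^2\,\beta_1(n)+\mathcal S(n,g).$$

*Proof.* The symbol is a constant multiple of
$$\hat W(-\zeta)\,a(\xi_4)\big(H_{n-1,n}(\xi_1-\xi_2+\xi_3)-H_{n-1,n}(\xi_3)\big).$$
It vanishes unless $|\xi_3-n|\le\rho+1$, so only boxes near $n$ contribute. On such a box we can truncate $H_{n-1,n}$ at frequency $O(|n|+L)$, which makes it tame. Boxes with $L=1$ contribute $\lessapprox\|g\|_2^2|n|^{-4s}$.

For $L\ge2$ write $W=W^\flat+W^\sharp$, with $W^\flat=\chi(2D/(RL))W$. The part $W^\flat$ forces $|\zeta|\le RL$. By the pairing property and Lemma 2.2, its total contribution is $\lessapprox\|g\|_2^2\beta_1(n)$.

The part $W^\sharp$ vanishes unless $L<16K'/R$. It is obtained from $|g|^2$ by the multiplier
$$\frac{1-\chi(2\zeta/(RL))}{1\pm i\zeta}.$$
The kernel of this multiplier is bounded, since that of $(1\pm\partial_x)^{-1}$ is. The second derivative of the multiplier has $L^1$ norm $O(L^{-2})$. Hence the kernel is $O((1+L|y|)^{-2})$, and $|W^\sharp|\lesssim L^{-1}\nu_N*|g|^2$.

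Expand in translates as in Lemma 2.2. Put two factors of $u$ in $L^\infty$, and pair each of the other two with a factor of $g$ in $L^2$. This gives $\mathcal S(n,g)$. ∎

## 4. Bilinear estimates

For a pair $P=(z,z',K)$, let $\mathcal L_P(\Lambda)$ be the closed set of times at which $(z,K)$ is $\Lambda$-light. Set
$$X_P=[u_{z,K},u_{z',K}]_{[0,T]},\qquad X_P(\Lambda)=[u_{z,K},u_{z',K}]_{\mathcal L_P(\Lambda)}.$$
For $M_0\ge R^2$ write $u^{lo}=\chi(D/M_0)u$ and $u^{hi}=u-u^{lo}$.

**Proposition 4.1.** *Let $0<\theta\le\frac12\min(s,1)$. The following hold with constants that depend on $\theta$, but not on $M_0$ or $\Lambda$.*

*(a) For coarse $P$,*
$$X_P\lessapprox N_P^{-2s+\theta},\qquad[u^{hi}_{z,K},u^{hi}_{z',K}]_{[0,T]}\lessapprox M_0^{-\kappa}N_P^{-2s+\theta}.$$

*(b) For fine $P$ and $\Lambda\ge1$, we have $X_P(\Lambda)\lessapprox\Lambda^CN_P^{-2s+\theta-\kappa}$.*

Define
$$A=\max\Big(1,\sup_{P\text{ coarse}}N_P^{2s-\theta}X_P\Big).$$
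This is finite, because $X_P\lesssim EN_P^{-2s}\|u\|_{L^\infty_{t,x}}^2$. Until the last paragraph of this section, constants may depend on $\Lambda$. They never depend on $A$.

For $0\le\gamma\le1$ let $\Gamma(r)=Ar^\theta+r^\gamma$, and consider the statement

**(H$_\gamma$)** *For every fixed $\Lambda\ge1$, all pairs satisfy $X_P(\Lambda)\lessapprox N_P^{-2s}\Gamma(N_P)$.*

Bernstein's inequality gives
$$
X_P\lesssim E^2N_P^{1-2s}, \tag{8}
$$
so (H$_1$) holds. We will lower $\gamma$ to $0$ in finitely many steps, and then bound $A$.

### Moving cutoffs

**Lemma 4.2.** *Assume (H$_\gamma$). Let $z\in\mathbb Z$, $r=|z|\ge RK$, $\Lambda\ge1$ and $m=r^{-1-2s}K$. There is a function $h\ge0$ with*
$$\int_0^Th\,dt\lessapprox r^{-2s}\Gamma(r)$$
*and the following property. Let $J$ be a time interval with $\int_Jh\le m$ that contains a time at which $(z,K)$ is $\Lambda$-light. Then there are polygonal functions $a_t:\mathbb R\to[0,1]$, Lipschitz in $t\in J$ and of variation $O(1)$ in $\xi$, such that:*

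*(i) $a_t=1$ on $[z-K,z+K]$ and $a_t=0$ outside $[z-4K,z+4K]$. Moreover, $(z,K)$ is $O(\Lambda)$-light throughout $J$.*

*(ii) Put $f=a_t(D)u$ and $S_f=2\operatorname{Im}\big(\bar f\,(i\partial_t-\omega(D))f\big)$. For a.e. $t\in J$ and all $g,W$ as in (7),*
$$\Big|\int WS_f\,dx\Big|\lessapprox\|g\|_2^2\,h(t)+\frac1K\sum_{|n-z|\le4K}\mathcal S(n,g).$$

*Proof.* **Step 1: a monotone frequency coordinate.** Let $\lambda=C_*\Lambda Er^{-1-2s}$, with $C_*=100\cdot4^s$. On $\Omega=\{n\in\mathbb Z:|n-z|\le r/3\}$ define
$$F_n(t)=\int H_{n,n+1}\,d\mu_t,\qquad Y_n(t)=n+F_n(t)/\lambda.$$
Let $\phi(t)$ be the Euclidean projection of $Y(t)$ onto the convex cone of nondecreasing sequences. This is the classical isotonic regression [BBBB]. We derive the properties that we need.

A *pool* is a maximal integer interval $[p,q)$ on which $\phi$ is constant. A *cut* is an $n$ with $n-1,n\in\Omega$ and $\phi_{n-1}<\phi_n$.

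Let $n$ lie in a pool $[p,q)$. Slightly lowering $\phi$ on $[p,n]$, or slightly raising it on $[n,q)$, preserves monotonicity. Minimality therefore gives
$$\sum_{p\le k\le n}(Y_k-\phi_k)\ge0\ge\sum_{n\le k<q}(Y_k-\phi_k).$$
It follows that on each pool $\phi$ equals the mean of $Y$, and that
$$
\min_{k\ge n}Y_k\le\phi_n\le\max_{k\le n}Y_k. \tag{9}
$$
It also follows that at a cut $n$, as long as the indices stay in $\Omega$,
$$0<l(\phi_n-\phi_{n-1})\le\sum_{j=0}^{l-1}(Y_{n+j}-Y_{n-1-j})\le l^2-\frac1\lambda\sum_{j=0}^{l-1}\mu_t([n-j,n+j]).$$
Taking $l=1$ gives $\phi_n-\phi_{n-1}\le1$. Taking $l=2\ell$ gives, for cuts with $|n-z|\le r/10$ and integers $1\le\ell\le r/10$,
$$
\mu_t([n-\ell,n+\ell])\le4\lambda\ell. \tag{10}
$$
Thus $(n,1)$ is $O(\Lambda)$-light at every such cut. By (L2), there is $\Lambda'=O(\Lambda)$ such that $t\in\mathcal L_P(\Lambda')$ for every pair $P$ near such a cut.

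By (2), $|F_n-F_z|/\lambda\le r/100$ on $\Omega$. Then (9) gives $|\phi_n-n-F_z/\lambda|\le r/100$, so every pool has diameter at most $r/50$. In particular, if a pool $[p,q)$ meets $[z-4K,z+4K]$, then both $p$ and $q$ are cuts within $r/10$ of $z$.

**Step 2: the speed of $\phi$.** Projection onto a closed convex set is a contraction, so $\phi$ is Lipschitz in time. There are finitely many possible partitions into pools. On the set of times with a given partition, $\phi$ is a fixed linear function of $Y$. Hence for a.e. $t$, if $n$ lies in the pool $[p,q)$,
$$
\lambda\dot\phi_n=\frac1{q-p}\sum_{p\le k<q}\dot F_k=\frac d{dt}\int H_{p,q}\,d\mu_t, \tag{11}
$$
where $p,q$ are held fixed in the derivative.

Let $\mathcal P$ be the set of pairs that are near some integer within $r/10$ of $z$. For $|n-z|\le4K$ put
$$h_n(t)=r^{-2s}+\sum_{P\in\mathcal P}\frac{K_P}{K_P+|n-z_P|}\Big(1+\frac{K_P}r\Big)^s1_{\mathcal L_P(\Lambda')}(t)\,b_P(t).$$
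If $n\in[p,q)$ and $P$ is near $p$ or $q$, then $|n-z_P|\lesssim q-p+K_P$. So (6), (11) and Step 1 imply
$$
\lambda|\dot\phi_n|\lessapprox h_n,\qquad\text{and}\qquad\beta_1(n)\lesssim h_n\ \text{ if $n$ is a cut}. \tag{12}
$$

At each scale $K_P$, the weights $K_P/(K_P+|n-z_P|)$ sum to $O(\log r)$. Pairs in $\mathcal P$ with $K_P\le r$ have $N_P\sim r$, and we apply (H$_\gamma$) to them. Those with $K_P>r$ are coarse and have $N_P\sim K_P$, and we use the definition of $A$. Since $\theta\le s/2$,
$$\int_0^Th_n\,dt\lessapprox r^{-2s}\Gamma(r)+\sum_{L>r}(L/r)^sAL^{-2s+\theta}\log L\lessapprox r^{-2s}\Gamma(r).$$

Let $\mathcal Z=\{z\pm K,z\pm4K\}$, and define
$$h=C_0\Big(\sum_{n\in\mathcal Z}h_n+\frac1K\sum_{|n-z|\le4K}h_n\Big).$$
By (12) we can choose $1\le C_0\lessapprox1$ so that $|\dot\phi_n|\le Kh/(4m)$ for $n\in\mathcal Z$.

**Step 3: the cutoff.** Let $(z,K)$ be $\Lambda$-light at $t_0\in J$, and put $c=F_z(t_0)/\lambda$. Lightness gives
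$$|Y_n(t_0)-n-c|\le(|n-z|+K)/C_*\qquad(n\in\Omega).$$
Both sequences $n\pm(|n-z|+K)/C_*$ are increasing. By (9), the same bound therefore holds for $\phi_n(t_0)$. Since $\int_Jh\le m$, we obtain
$$|\phi_n(t)-n-c|\le K/2\qquad(n\in\mathcal Z,\ t\in J).$$
Define the polygonal function $a_t$ by
$$a_t(n)=\chi\Big(\frac{\phi_n(t)-z-c}{3K/2}\Big)\quad(n\in\Omega),\qquad a_t(n)=0\quad(n\notin\Omega).$$
Monotonicity of $\phi$ gives the variation bound and the claims about $a_t$ in (i). Since $\phi_{z+K}>\phi_{z-K}$, there is a cut within $K$ of $z$ at every $t\in J$. By (L2), this proves the rest of (i).

**Step 4: the source.** Since $|u|^2|f|^2$ is real,
$$S_f=2\iota\operatorname{Im}\big(\bar f\,[a_t(D),|u|^2]u\big)+2\operatorname{Re}\big(\bar f\,\dot a_t(D)u\big).$$
For the first term write
$$a_t=\sum_n\big(a_t(n)-a_t(n-1)\big)H_{n-1,n}.$$
The coefficients are $O(1/K)$, and they vanish unless $n$ is a cut with $|n-z|\le4K$. Lemma 3.2 and (12) give the required bound.

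For the second term, note that $\dot a_t(n)$ is constant on pools, is $O(|\dot\phi_n|/K)$, and vanishes for $|n-z|\ge4K$. Consider a pool $[p,q)$ on which it is nonzero, and let $Q=q-p\le8K$. Let $\tau$ be the polygonal interpolant of the indicator of this pool. Then
$$\Big|\int W\bar f\,\tau(D)u\,dx\Big|\lesssim\|g\|_2^2\iint_{\substack{|\xi-p|\le Q\\|\xi'-p|\le8K}}\frac{|\hat u(\xi)||\hat u(\xi')|}{1+|\xi-\xi'|}\,d\xi\,d\xi'.$$
We apply (10) at the cut $p$. By Young's inequality, the region $|\xi'-p|\le4Q$ contributes $O(\lambda Q\log r)$ to the double integral. By Cauchy–Schwarz, each remaining shell $|\xi'-p|\sim L$ contributes
$$\lesssim L^{-1}(\lambda Q^2)^{1/2}(\lambda L^2)^{1/2}=\lambda Q.$$
There are $O(\log r)$ shells. Summing over pools and using (12), the second term contributes
$$\lessapprox\|g\|_2^2\,K^{-1}\sum_{|n-z|\le4K}\lambda|\dot\phi_n|\lessapprox\|g\|_2^2\,h.\qquad∎$$

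### The self-improving estimate

**Lemma 4.3.** *Assume (H$_\gamma$). Let $z,z'\in\mathbb Z$, and put $d=|z-z'|$, $M=\min(|z|,|z'|)$ and $N=\max(|z|,|z'|)$. Suppose that*
$$RK\le\min(|z|,d),\qquad RK'\le\min(|z'|,d).$$
*Let $\mathcal L$ be the set of times at which both $(z,K)$ and $(z',K')$ are $\Lambda$-light. Then*
$$[u_{z,K},u_{z',K'}]_{\mathcal L}\lessapprox M^{-\kappa}N^{-2s}\Gamma(N).$$

*Proof.* Write $\Gamma=\Gamma(N)$ and $\Delta=|\omega'(z)-\omega'(z')|$. Lemma 4.2 supplies $m,h$ for $(z,K)$, and $m',h'$ for $(z',K')$. Partition $[0,T]$ into
$$n_*\lessapprox1+\Gamma|z|^{-2s}/m+\Gamma|z'|^{-2s}/m'$$
intervals, on each of which $\int(h/m+h'/m')\,dt\le1$. Let $\mathcal J$ be the union of those that meet $\mathcal L$.

On each of these intervals, Lemma 4.2 gives $f=a_t(D)u$ localized near $z$ and $g=\tilde a_t(D)u$ localized near $z'$. By (i),
$$\|f\|_2^2\lessapprox m,\qquad\|g\|_2^2\lessapprox m',\qquad[u_{z,K},u_{z',K'}]_{\mathcal L}\lesssim[f,g]_{\mathcal J}<\infty.$$

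**The Morawetz identity.** We have $\partial_t|f|^2+\partial_xj_f=S_f$, where $j_f$ is the quadratic expression in $f,\bar f$ with symbol
$$\frac{\omega(\xi)-\omega(\xi')}{\xi-\xi'}=\int_0^1\omega'(\xi'+\tau(\xi-\xi'))\,d\tau.$$
On the square $|\xi-z|,|\xi'-z|\le8K$, this symbol minus $\omega'(z)$ has derivatives of order $l\ge0$ bounded by $C_{\alpha,l}K^{1-l}|z|^{\alpha-2}$. Localizing smoothly to that square gives
$$
j_f=\omega'(z)|f|^2+\iint k(y_1,y_2)f(x-y_1)\bar f(x-y_2)\,dy_1dy_2,\qquad\|k\|_1\le C_\alpha K|z|^{\alpha-2}. \tag{13}
$$
Here $k$ is independent of time and $C_\alpha$ is independent of $R$. By Lemma 2.1, $\|k\|_1\le C_\alpha\Delta/(c_\alpha R)$. We fix $R$ so that this is at most $\Delta/4$. The same statements hold for $g$.

Let $\mathcal T=(1+\partial_x)^{-1}$, so that $\partial_x\mathcal T=1-\mathcal T$. Then
$$
\begin{aligned}
\frac d{dt}\int|f|^2\,\mathcal T|g|^2={}&\int\big(j_f|g|^2-|f|^2j_g\big)-\int\big(j_f\,\mathcal T|g|^2-|f|^2\,\mathcal Tj_g\big)\\
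&+\int S_f\,\mathcal T|g|^2+\int S_g\,\mathcal T^*|f|^2.
\end{aligned}
$$
This also holds with $f$ translated by any $y$. Integrate over each interval of $\mathcal J$, sum over the intervals, and then take the supremum in $y$.

By (13) and Cauchy–Schwarz, the first term on the right yields $\Delta[f,g]_{\mathcal J}$, up to an error of at most $\frac12\Delta[f,g]_{\mathcal J}$. Since $\mathcal T:L^1\to L^\infty$ is bounded and $T\le1$, the boundary terms and the second term are $\lessapprox n_*mm'$. Lemma 4.2(ii) bounds the last two terms. We obtain
$$
\Delta[f,g]_{\mathcal J}\lessapprox\Gamma\big(|z|^{-2s}m'+|z'|^{-2s}m\big)+\Sigma+\Sigma', \tag{14}
$$
where
$$\Sigma=\sup_y\max_{|n-z|\le4K}\int_{\mathcal J}\mathcal S(n,g(\cdot+y))\,dt,$$
and $\Sigma'$ is defined symmetrically.

By Lemma 2.1, the first term on the right of (14) is
$$
\Gamma(MN)^{-2s}\Big(\frac K{|z|}+\frac{K'}{|z'|}\Big)\lesssim\Gamma(MN)^{-2s}\min(1,d/M)\lesssim\Delta M^{-\kappa}N^{-2s}\Gamma. \tag{15}
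$$

**The terms $\Sigma$ and $\Sigma'$.** Every $u_{w,L}$ occurring in $\Sigma$ has Fourier support within $1700d/R\le d/100$ of $z$. We claim that on $\mathcal J$,
$$
L^{-1}\|u_{w,L}\|_\infty^2\lessapprox|z|^{-\min(1,2s)}\min(1,d/|z|)\lesssim\Delta M^{-\kappa}. \tag{16}
$$
The second inequality is Lemma 2.1. For the first there are three cases.

- If $d\le|z|$, Bernstein's inequality and the lightness of $(z,K)$ give the bound $|z|^{-1-2s}d$.
- If $d>|z|$ and $L\le|z|/(1000R)$, the support lies in $|\xi|\ge|z|/2$. Bernstein's inequality and (2) give $|z|^{-2s}$.
- If $d>|z|$ and $L>|z|/(1000R)$, the support lies in $|\xi|\lesssim L$. Then (3) gives $L^{-\min(1,2s)}\lesssim|z|^{-\min(1,2s)}$.

Put $U=\chi(100(D-z)/d)u$ and $U'=\chi(100(D-z')/d)u$. The functions $u_{w',L}$ in $\Sigma$ are tame multipliers applied to $U$, and $g=\tilde a_t(D)U'$. So (16) and its symmetric version give
$$\Sigma+\Sigma'\lessapprox\Delta M^{-\kappa}[U,U']_{\mathcal J}.$$

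It remains to show that $[U,U']_{\mathcal J}\lessapprox N^{-2s}\Gamma$. If $d<2R$, this follows from Bernstein's inequality and (2). Otherwise, decompose $U$ and $U'$ at the dyadic scale $K''\in(d/(4R),d/(2R)]$. This produces $O(1)$ pairs $P$, all with $N_P\sim N$. By Lemma 4.2(i) and (L2), each satisfies $\mathcal J\subset\mathcal L_P(C\Lambda)$. The bound now follows from (H$_\gamma$).

Combining this with (14) and (15), and dividing by $\Delta$, proves the lemma. ∎

### Proof of Proposition 4.1

Assume (H$_\gamma$). A fine pair has $|z'|\ge0.9N_P$, so it satisfies the hypotheses of Lemma 4.3 with $K'=K$. Using (L2) for the point $(z',K)$, we get
$$
X_P(\Lambda)\lessapprox N_P^{-2s-\kappa}\Gamma(N_P)\qquad(P\text{ fine}). \tag{17}
$$
Coarse pairs satisfy $X_P\le AN_P^{-2s+\theta}$ by definition. Hence (H$_\gamma$) implies (H$_{\max(\gamma-\kappa,0)}$). After $\lceil1/\kappa\rceil$ steps we reach (H$_0$). From now on, $\Gamma(r)\sim Ar^\theta$.

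Let $P=(z,z',K)$ be coarse. Decompose $u^{hi}$ smoothly into shells $M\le|\xi|\le4M$, with $M=2^jM_0$ and $j\ge0$. Split each shell using $\psi$, at the largest dyadic scale $L\le M/R^2$. Only shells with $M\le1001RK$ meet the supports of $u_{z,K}$ and $u_{z',K}$, so $L\le K/4$.

This expresses $u^{hi}_{z,K}$ and $u^{hi}_{z',K}$ as sums of $O(\log N_P)$ tame multipliers applied to pieces $u_{w,L}$ and $u_{w',L'}$, respectively. The centres satisfy
$$|w-w'|\ge RK/2,\qquad\min(|w|,|w'|)\ge M_0/2,\qquad\max(|w|,|w'|)\sim N_P.$$
Also $|w|\lesssim L\le|w|/R$, and likewise for $w',L'$. So the pieces are always $O(1)$-light by (L1), and Lemma 4.3 applies. It gives
$$
[u^{hi}_{z,K},u^{hi}_{z',K}]_{[0,T]}\lessapprox AM_0^{-\kappa}N_P^{-2s+\theta}. \tag{18}
$$

For large $N_P$ take $M_0=N_P^{\theta/2}$. Then $u_{z,K}=u^{hi}_{z,K}$, and Bernstein's inequality gives $[u_{z,K},u^{lo}_{z',K}]_{[0,T]}\lesssim E^2M_0N_P^{-2s}$. Therefore
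$$N_P^{2s-\theta}X_P\lessapprox AN_P^{-\kappa\theta/2}.$$
The left side is thus at most $A/2$ once $N_P\ge N_1$, for some $N_1=CE^C$. For $N_P<N_1$ it is $O(E^2N_1)$, by (8). Since $A$ is finite, we conclude that $A\le CE^C$.

Together with (18), this proves (a). Estimate (17) proves (b) for $\Lambda=1$. For general $\Lambda$, apply that case with $E$ replaced by $\Lambda E$. This preserves (2), and turns $\Lambda$-lightness into $1$-lightness. ∎

## 5. Proof of Theorem 3

Let $\Pi_M$ be the Fourier projection onto $M\le1+|\xi|<2M$.

**Lemma 5.1.** *For dyadic $M\ge1$ and $\theta$ as in Proposition 4.1,*
$$\|\Pi_M(|u|^2u)\|_{L^2([0,T]\times\mathbb X)}\lessapprox M^{-s+\alpha-\kappa+\theta}.$$

*Proof.* Let $v_L=\chi(D/L)u$ and $L_0=R^2M$. In $\Pi_M(|v_{L_0}|^2v_{L_0})$, one input frequency satisfies $1+|\xi_i|\ge M/3$. By Young's inequality, (2) and (3), this term is $\lessapprox M^{-s+(1-2s)_+}$ in $L^2_x$.

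For $L\ge L_0$, write $|v_{2L}|^2v_{2L}-|v_L|^2v_L$ as three products, each with a factor $v_{2L}-v_L$ or its conjugate. Decompose all factors at scale $K=L/(8R)$. A contributing triple contains frequencies with
$$L\le\max|\xi_i|\le4L,\qquad|\xi_1-\xi_2+\xi_3|\le2M.$$
After possibly exchanging $\xi_1$ and $\xi_3$, we have $|\xi_3|\ge L/3$, and hence $L/4\le|\xi_1-\xi_2|\le5L$. So the first two pieces form a coarse pair with $N_P\sim L$.

By Proposition 4.1(a) and (2), the product is $\lessapprox L^{-2s+\theta/2}$ in $L^2_tL^1_x$. Bernstein's inequality and summation over $L$ give $M^{1/2-2s+\theta/2}$. Finally, $\frac12-s\le(1-2s)_+=\alpha-\kappa$. ∎

By reflection, it suffices to prove Theorem 3 with $H=H_{N,2N}(\xi)$ in place of $H_{N,2N}(|\xi|)$. We may assume that $N$ is large in terms of $\alpha$ and $s$.

**Parameters.** Let $C_1\ge1$ be the exponent of $\Lambda$ in Proposition 4.1(b) when $\theta=\kappa/4$. Set
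$$\eta=\frac\kappa{20C_1},\qquad M_0=N^\eta,\qquad\Lambda=N^{2\eta}.$$
Then fine pairs with $N_P\sim N$ satisfy
$$
X_P(C\Lambda)\lessapprox N^{-2s-\kappa/2}\le M_0^{-\kappa}N^{-2s}. \tag{19}
$$
We use Proposition 4.1(a) and Lemma 5.1 with $\theta=\kappa\eta/4$. We will prove
$$
\Big|\int H\,d(\mu_T-\mu_0)\Big|\lessapprox N^{-2s-\theta}, \tag{20}
$$
which gives the theorem with $\delta=\theta/2$.

**Step 1: moving the corners to light points.** Let $\lambda=\Lambda EN^{-1-2s}$ and $G_n(t)=\int(\xi-n)_+\,d\mu_t$. For $z\in\{N,2N\}$ define the sup-convolution
$$\mathcal G_z(t)=\max_{n\in\mathbb Z\cap[N/2,3N]}\Big(G_n(t)-\frac\lambda2(n-z)^2\Big).$$
By (2), $|G_n-G_z|\lesssim EN^{-2s}|n-z|$. So every maximizer satisfies $|n-z|\lesssim N/\Lambda$, and $0\le\mathcal G_z-G_z\lesssim EN^{1-2s}/\Lambda$. It follows that
$$
\frac{\mathcal G_N-\mathcal G_{2N}}N=\int H\,d\mu_t+O(EN^{-2s}/\Lambda). \tag{21}
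$$
Comparing a maximizer $n$ with $n\pm l$, for integers $1\le l\le N/4$, gives
$$\int(l-|\xi-n|)_+\,d\mu_t=G_{n+l}+G_{n-l}-2G_n\le\lambda l^2.$$
Hence $(n,1)$ is $O(\Lambda)$-light.

Let $p(t)$ and $q(t)$ be the least maximizers for $z=N$ and $z=2N$. Put
$$H^t(\xi)=N^{-1}\big((\xi-p(t))_+-(\xi-q(t))_+\big).$$
This function vanishes for $\xi\le N/2$, has Lipschitz constant $1/N$, and satisfies $\|H^t-H\|_\infty\lesssim1/\Lambda$.

A maximum of finitely many $C^1$ functions is Lipschitz, and its derivative agrees a.e. with that of any maximizing function. By (4) and (21), it therefore remains to bound
$$\int_0^T\mathcal Q_{H^t}(u,u,u,u)\,dt.$$
Split each input as $u^{lo}+u^{hi}$.

**Step 2: at most one low input.** Apply Lemma 3.1, noting that $q-p\sim N$. Boxes with $L=1$ contribute $\lessapprox N^{-1-4s}$.

At a scale $L\ge2$, only $O(1+N/L)$ boxes are ever near $p(t)$ or $q(t)$. Whenever a box is near one of these points, both of its pairs satisfy $t\in\mathcal L_P(C\Lambda)$ and $N_P\sim N+L$. If such a pair is fine, then $N_P\sim N$. At least one of the two pairs has two high inputs.

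Use (5) and Cauchy–Schwarz in time, with Proposition 4.1(a) for coarse pairs and (19) for fine pairs. The total is
$$\lessapprox\sum_L\Big(1+\frac NL\Big)\min\Big(1,\frac LN\Big)M_0^{-\kappa/2}(N+L)^{-2s+\theta}\log^C(N+L)\lessapprox N^{-2s-\theta}.$$

**Step 3: at least two low inputs.** With three or four low inputs, all frequencies are $O(M_0)$, so the symbol vanishes.

Suppose there are exactly two low inputs, in positions of opposite parity. The other two frequencies differ by at most $4M_0$. So the symbol is $O(M_0/N)$, and it vanishes unless both of them exceed $N/4$. Since $\|\widehat{u^{lo}}\|_1^2\lesssim EM_0$, these terms are $\lessapprox M_0^2N^{-1-2s}$.

The two remaining terms are $-2Z_{H^t}$ and $2\overline{Z_{H^t}}$, where $v=u^{lo}$ and
$$Z_H=\int v^2\,\bar u\,\overline{H(D)u}\,dx=c\iint\widehat{v^2}(\xi+\xi')H(\xi)\,\overline{\hat u(\xi)\hat u(\xi')}\,d\xi\,d\xi'.$$
Replacing $H^t$ by $H$ costs $\lessapprox M_0\Lambda^{-1}N^{-2s}=N^{-2s-\eta}$.

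The term $Z_H$ is nonresonant. On its support, $\xi\ge N$ and $|\xi+\xi'|\le4M_0$, so $\omega(\xi)+\omega(\xi')\sim\xi^\alpha$. With $\mathcal N=\iota|u|^2u$, equation (1) gives
$$(\omega(\xi)+\omega(\xi'))\,\hat u(\xi)\hat u(\xi')=i\partial_t\big(\hat u(\xi)\hat u(\xi')\big)-\hat{\mathcal N}(\xi)\hat u(\xi')-\hat u(\xi)\hat{\mathcal N}(\xi').$$
Insert this into $Z_H$ and integrate by parts in time. We have $\|\widehat{v^2}\|_1\lessapprox M_0$. By (1) and Lemma 5.1,
$$\int_0^T\|\partial_t\widehat{v^2}\|_1\,dt\lesssim M_0E^{1/2}\|\partial_tv\|_{L^1_tL^2_x}\lessapprox M_0^3.$$
Young's inequality, (2) and Lemma 5.1 now give
$$\Big|\int_0^TZ_H\,dt\Big|\lessapprox M_0^3N^{-2s-\alpha}+M_0\sum_{\substack{M\gtrsim N\\ \text{dyadic}}}M^{-\alpha-s}M^{-s+\alpha-\kappa+\theta}\log^CM\lessapprox M_0^3N^{-2s-\kappa+\theta}.$$

Since $\eta\le\kappa/20$, every bound in this step is $\lessapprox N^{-2s-\theta}$, as is the error in (21). This proves (20).

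The number of iterations in Section 4, and all the constants, are uniform when $s$ ranges over a compact subset of $(s_c,\infty)$. The same is therefore true of $C$ and $\delta$. ∎

## 6. Proofs of Theorems 1 and 2

For $\sigma>\frac12$, the algebra property of $H^\sigma$ gives local well-posedness and persistence of higher regularity. A solution continues as long as its $H^\sigma$ norm stays bounded. By approximation of the data, it suffices to prove the estimates for $u_0\in\bigcap_kH^k$.

Put $e_N(t)=\int H_{N,2N}(|\xi|)\,d\mu_t$. For $a>0$,
$$\|u(t)\|_{H^a}^2\sim\mathcal E_a(t):=\|u(t)\|_2^2+\sum_{N\ge1\text{ dyadic}}N^{2a}e_N(t).$$

**Proof of Theorem 2(a).** Choose $\delta$ in Theorem 3 uniformly for exponents in $[s,\sigma]$. Let $s\le a\le a'\le\min(a+\delta/4,\sigma)$. Then (2) holds with exponent $a$ and $E\sim1+\sup_{[0,T]}\|u\|_{H^a}^2$. Apply Theorem 3 on consecutive time intervals of length at most $1$, and sum over $N$. With conservation of mass, this gives
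$$\sup_{[0,T]}\|u\|_{H^{a'}}^2\lesssim\|u_0\|_{H^{a'}}^2+(1+T)\Big(1+\sup_{[0,T]}\|u\|_{H^a}\Big)^C.$$
Finitely many iterations lead from $a=s$ to $a'=\sigma$. ∎

**Proof of Theorem 2(b).** Suppose that $\mathcal E_s(t)\le\mathcal E_s(0)+3$ on $[0,T]$, with $T\le1$. Then (2) holds with $E\sim1+\|u_0\|_{H^s}^2$. By Theorem 3, there is $N_1=CE^C$ such that the terms with $N>N_1$ change $\mathcal E_s$ by at most $1$.

For $N\le N_1$, conservation of mass gives
$$|\dot e_N|=\Big|\frac d{dt}\int\big(1-H_{N,2N}(|\xi|)\big)\,d\mu_t\Big|\le2\|u\|_2\,\big\|1_{|D|\le2N}(|u|^2u)\big\|_2.$$
By Lemma 5.1, these terms change $\mathcal E_s$ by at most $CT^{1/2}(EN_1)^C$. This is at most $1$ if $T\le C'^{-1}E^{-C'}$, with $C'$ large.

For such $T$, the assumed bound improves to $\mathcal E_s(t)\le\mathcal E_s(0)+2$. By continuity, it holds for $t\le C'^{-1}E^{-C'}$ as long as the solution exists. Part (a) then rules out blowup in that interval. ∎

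**Proof of Theorem 1.** For $\iota=1$, conservation of mass and energy bounds $\|u(t)\|_{H^{\alpha/2}}$ by $C(1+\|u_0\|_{H^\sigma})^2$ throughout the lifespan. Since $\alpha>\frac12$, we have $\alpha/2>s_c$. Theorem 2(a) with $s=\alpha/2$ gives the polynomial bound, and hence global existence for $t\ge0$. The symmetry $u(t)\mapsto\bar u(-t)$ handles negative times. ∎
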